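\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{exam}[theo]{Example}

\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\mbf}{\mathbf}
\newcommand{\Qpb}{\overline{\mathbf Q}_p}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\unr}{unr}
\DeclareMathOperator{\gap}{gap}

\title{Endoscopy and the locally analytic socle}
\author{Claude}
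\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an endoscopic multiplicity formula, valid at every finite slope, for $p$-adic automorphic forms on definite unitary and odd orthogonal groups which lie in a supercuspidal packet at one place. At an endoscopic crystalline point with two non-critical summands, it shows that a signed sum of the multiplicities of each companion constituent is given by a Kazhdan--Lusztig polynomial. The statement of Breuil's socle conjecture therefore holds at such points for the packet as a whole. We show that it fails for the individual members of the packet.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p$, a totally real field $F$ and a finite place $v_0\nmid p$ of $F$. Two families of groups $\mbf G=\mbf G_n$ over $F$ will be treated together.
\begin{itemize}
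\item \emph{Case U.} $E/F$ is a CM extension in which the places above $p$ split, $v_0$ does not split, and no finite place other than $v_0$ ramifies. The group $\mbf G$ is unitary in $n$ variables, and $N=n$.
\item \emph{Case O.} $E=F$ and $p$ is odd. The group $\mbf G$ is special orthogonal in $2n+1$ variables, and $N=2n$.
\end{itemize}
In both cases $\mbf G$ is a pure inner form of the quasi-split group, compact at infinity and trivial as an inner form at the finite places other than $v_0$. Such a form exists for every $n$, since nothing is prescribed at $v_0$. Put $G=\mbf G(F\otimes\mbf Q_p)$.

We also fix a discrete $L$-parameter $\phi$ at $v_0$ which is trivial on $\mathrm{SL}_2$. It is a sum of distinct irreducible representations of the Weil group, and its centralizer $S$ has one factor $\{\pm1\}$ for each of them. Every member $\pi$ of the packet $\Pi_\phi$ of $\mbf G(F_{v_0})$ determines a character $\langle\cdot,\pi\rangle$ of $S$. It also determines a locally analytic representation $V_\pi$ of $G$, its multiplicity space in the locally analytic vectors of completed cohomology.

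\subsection{Companion constituents}

The adjunction formula of Bergdall and Chojecki \cite{bc} produces maps from principal series to representations such as $V_\pi$. It assumes that certain characters, strongly linked to a given one, are absent from the Emerton--Jacquet module. The global question behind this hypothesis is which of these characters occur, and which constituents of principal series embed in a given Hecke eigenspace.

Breuil conjectured an answer for unitary groups \cite[Conjecture 6.1]{br}. Let $r$ be an irreducible automorphic Galois representation which is crystalline and generic at $p$. To a refinement $R$ of $r$ and an element $w$ of the Weyl group one attaches an irreducible locally analytic representation $C(R,w)$. It is locally algebraic when $w$ is the longest element $w_0$. The conjecture says that $C(R,w)$ embeds in the eigenspace of $r$ exactly when $w\geq w_R$ in the Bruhat order, where $w_R$ is the relative position of $R$ and the Hodge filtration. One calls $R$ \emph{non-critical} if $w_R=w_0$. Breuil, Hellmann and Schraen proved the conjecture under Taylor--Wiles hypotheses \cite{bhs}.

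This paper concerns endoscopic forms, for which $r$ is reducible. They always have critical refinements, and they never satisfy the Taylor--Wiles hypotheses. The conjecture cannot extend to them as it stands. By Arthur's formula, $C(R,w_0)$ embeds in the eigenspace $V_\pi[r]$ only for those $\pi$ which satisfy a sign condition. We determine what becomes of this condition for the other constituents.

\subsection{Statement of the multiplicity formula}

A \emph{point} is a pair $z=(r,\theta)$ made of a Galois representation and a character of the diagonal torus of $G$. Let $m_\pi(z)$ be the dimension of its generalized eigenspace in the overconvergent forms of type $\pi$ and of the weight of $\theta$. Put $m(z)=\sum_\pi m_\pi(z)$.

An element $s\neq\pm1$ of $S$ cuts $\phi$ in two, and so defines an endoscopic group $\mbf G_{n_1}\times\mbf G_{n_2}$ with a packet on each factor. Two points $z_1,z_2$ for the factors give several points $\sigma(z_1,z_2)$ for $\mbf G$. Up to twists, one adds the Galois representations and interleaves the characters according to a shuffle $\sigma$.

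\begin{theoA}[Theorem \ref{theo:formula}]
For each $s\neq\pm1$ in $S$ there is a non-zero integer $b(s)$ such that, for every point $z$,
\[
\sum_{\pi\in\Pi_\phi}\langle s,\pi\rangle\, m_\pi(z)=b(s)\sum_{\sigma(z_1,z_2)=z}\sgn(\sigma)\,m(z_1)\,m(z_2).
\]
\end{theoA}

Nothing is assumed about the slope, the weight or the residual representation.

\subsection{Consequences for the socle}

Let $\psi$ be a generic cohomological Arthur parameter which is equal to $\phi$ at $v_0$. Assume that it is unramified at $p$, with distinct Satake parameters. Let $r$ be its Galois representation, $S_\psi\subset S$ its centralizer, and $\eta_\psi$ the character of $S_\psi$ which singles out the automorphic members of $\Pi_\phi$. Let $d(\psi)\geq 1$ be the dimension of the space of tame fixed vectors.

We write $c_\pi(R,w)$ for the multiplicity of $C(R,w)$ in the generalized eigenspace of $r$, as defined in Section \ref{subsec:O}. It is non-zero exactly when $C(R,w)$ embeds in $V_\pi[r]$. Each $s\neq\pm1$ in $S_\psi$ gives a decomposition $r=r_1\oplus r_2$.

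\begin{theoB}[Theorem \ref{theo:KL}]
Let $R$ be a refinement of $r$ which induces non-critical refinements of $r_1$ and $r_2$. Then for every $w$,
\[
\sum_{\pi\in\Pi_\phi}\langle s,\pi\rangle\, c_\pi(R,w)=(-1)^{\ell(w_0)-\ell(w)}\,\eta_\psi(s)\,[S:S_\psi]\,d(\psi)\,P_{w_R,w}(1),
\]
where $P_{w_R,w}$ is the Kazhdan--Lusztig polynomial. Moreover $C(R,w)$ embeds in $\bigoplus_\pi V_\pi[r]$ if and only if $w\geq w_R$.
\end{theoB}

So every predicted constituent occurs, for a member of the packet whose sign alternates with the length of $w$. The case $w=w_0$ is Arthur's formula. The refinement $R$ itself may be very critical, and the Schubert varieties involved may be singular (Example \ref{exam:singular}). If neither summand has a critical refinement, the theorem applies to every $R$. When $R$ is only assumed non-critical on each cuspidal summand of $\psi$, we prove a version of the formula modulo $2$ (Theorem \ref{theo:parity}).

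The sum over the packet cannot be removed.

\begin{theoC}[Theorems \ref{theo:nonclassical} and \ref{theo:missing}]
\leavevmode
\begin{enumerate}
\item For every $\psi$ as above there is a point $z$ of dominant weight, with Galois representation $r$, such that $m_\pi(z)$ is positive and independent of $\pi$. For a non-automorphic member $\pi$, it is a crystalline point of dominant weight which is not classical.
\item Suppose that some $\psi$ as above is endoscopic. Then there are such a $\psi$, an automorphic member $\pi$ and a critical refinement $R$ for which $C(R,w)$ does not embed in $V_\pi[r]$ for any $w\neq w_0$.
\end{enumerate}
\end{theoC}

The limits of these results should be stated. The hypothesis at $v_0$ is used in an essential way, to realize all the signs on a single group. We do not prove the existence of all constituents when a summand is critically refined. Finally, Theorem B does not say whether $C(R,w)$ also occurs with the opposite sign. It never does for $w=w_0$, and Theorem \ref{theo:missing} gives cases where it does not for $w=w_R$.

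\subsection{Methods}

Arthur's sign depends on the way in which the weights of the two summands interlace. This is not a $p$-adically continuous quantity. However, at a classical point of small slope the weights interlace in the same way as the Frobenius eigenvalues, and the latter interlacing is constant in families. Theorem A therefore holds at such points, and it extends to all points because traces of compact operators are analytic in the weight. This is done in Section \ref{sec:formula}.

In the situation of Theorem B, the right-hand side of Theorem A vanishes at all the companion points of $R$ but one. The alternating sum which expresses a simple module in terms of Verma modules then has a single non-zero term, so no cancellation can occur. The details are in Section \ref{sec:socle}. We use neither patching nor the local model of the trianguline variety.

\subsection{Earlier work}

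Ludwig \cite{lu} and Johansson and Ludwig \cite{jl} discovered that the non-automorphic members of endoscopic packets of $\mathrm{SL}_2$ contribute overconvergent eigenforms at critical points. The paper \cite{jl} computes this contribution by comparison with $\GL_2$, and gives a heuristic for general groups in terms of stacks of Galois representations. Theorem C(1) establishes their phenomenon in every rank.

Bella\"iche found singular endoscopic points on unitary eigenvarieties \cite{be}. Morphisms between eigenvarieties which interpolate endoscopic transfer appear in work of White and of Majumdar \cite{ma}. What is needed here is an exact identity between multiplicities, with signs. The method of interpolating an identity of traces is due to Chenevier \cite{ch}; see also \cite{ur}. The exact functor on category $\mc O$ and its use together with Kazhdan--Lusztig theory come from \cite{bhs}, and are developed further in \cite{hhs}.

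\subsection{Notations}

We identify $\Qpb$ with $\mbf C$, and let $L\subset\Qpb$ be a large finite extension of $\mbf Q_p$. In Case U we choose a place $\tilde v$ of $E$ above each split place $v$, and identify $E_{\tilde v}$ with $F_v$. In Case O we put $\tilde v=v$.

The letter $\tau$ denotes an embedding $F\to\Qpb$, or the corresponding real place. We write $\tau\mid v$ if it induces $v$. For integers $a=(a_\tau)_{\tau\mid v}$, let $x^a$ be the character $\prod\tau^{a_\tau}$ of $F_v^\times$. Local class field theory sends uniformizers to geometric Frobenius elements. The cyclotomic character $\varepsilon=x|x|$ has Sen weight $1$, and $\unr(\varphi)$ is the unramified character sending a uniformizer to $\varphi$.

Let $B\subset G$ be the standard Borel subgroup, with modulus $\delta_B$ and torus $T=\prod_{v\mid p}(F_v^\times)^n$. Let $T_0$ be the maximal compact subgroup of $T$. Let $T^+$ (resp.\ $T^{++}$) be the set of $t\in T$ with $\val\alpha(t_v)\geq0$ (resp.\ $>0$) for all $v$ and all positive roots $\alpha$. An algebraic weight is a collection $\lambda=(\lambda_\tau)$ of elements of $\mbf Z^n$. We let $\gap(\lambda)$ be the minimum of $\langle\lambda_\tau,\alpha^\vee\rangle$ over all $\tau$ and all simple roots $\alpha$.

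The Weyl group $W$ is $\prod_\tau\mf S_N$ in Case U. In Case O it is the centralizer of $w_0$ in $\prod_\tau\mf S_N$, and its Bruhat order is the induced one. We write $M(\nu)$ and $L(\nu)$ for the Verma module and the simple module of highest weight $\nu$ over the Lie algebra $\mf g$ of $G$.

Given $n=n_1+n_2$, a \emph{shuffle} is an element of $\mf S_n$ which is increasing on $\{1,\dots,n_1\}$ and on its complement. It acts on $n$-tuples by $(\sigma a)_{\sigma(i)}=a_i$. For a family of shuffles $(\sigma_\tau)$ we put $\sgn(\sigma)=\prod_\tau\sgn(\sigma_\tau)$. A family $(\sigma_v)_{v\mid p}$ is regarded as indexed by $\tau$, with $\sigma_\tau=\sigma_v$ for $\tau\mid v$.

\section{Reminders}

\subsection{Arthur's multiplicity formula}

Fix an ideal $\mf n$ of $F$ prime to $p$. In Case U it is supported at split places, and in Case O it is trivial. At $v\mid\mf n$ let $K_v\subset\GL_n(F_v)$ be the principal congruence subgroup of level $\mf n$. At the other finite places $v\nmid pv_0$ let $K_v$ be hyperspecial, chosen so that the spherical member of each unramified packet has trivial character. Put $K=\prod_{v\nmid pv_0}K_v$.

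The map $\pi\mapsto\langle\cdot,\pi\rangle$ identifies $\Pi_\phi$ with the set of characters of $S$ taking a prescribed value at $-1$. All members of $\Pi_\phi$ are supercuspidal \cite{mo}.

\begin{defi}
A parameter of weight $\lambda$ for $\mbf G$ is an isobaric sum $\psi$ on $\GL_N(\mbf A_E)$ of distinct unitary cuspidal representations, which are conjugate self-dual of sign $(-1)^{n-1}$ in Case U and symplectic in Case O, such that:
\begin{enumerate}
\item $\psi_\infty$ is the parameter of the finite-dimensional representation $L(\lambda)^\vee$;
\item $\psi_{v_0}=\phi$, and $\psi$ is unramified outside $p\mf nv_0$;
\item the dimension $d(\psi)$ of $\bigotimes_{v\mid\mf n}\psi_{\tilde v}^{K_v}$ is not zero.
\end{enumerate}
\end{defi}

The group $S_\psi$ has one factor $\{\pm1\}$ for each cuspidal summand, and localization at $v_0$ embeds it in $S$.

The local components of $\psi$ are tempered. There is a semisimple representation $r(\psi)$ of $\Gal_E$ which corresponds to $\psi|\cdot|^{(1-N)/2}$ at every finite place; see \cite[Theorem 2.1.1]{blggt} and \cite{ca}. It is de Rham at $p$, with Sen weights $k_{\tau,1}>\dots>k_{\tau,N}$, where
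\[
k_{\tau,i}=\lambda_{\tau,i}+1-i\qquad(1\leq i\leq n).
\]
In Case O, $k_{\tau,N+1-i}=1-N-k_{\tau,i}$.

Let $s\neq\pm1$ be in $S$. Let $N_1,N_2$ be the dimensions of its eigenspaces in $\phi$ for $+1$ and $-1$, and let $n_1,n_2$ be the corresponding ranks. If $s\in S_\psi$, then $r(\psi)=r_1\oplus r_2$ accordingly. Let $\omega_\tau$ be the shuffle such that $k_{\tau,i}$ is a weight of $r_1$ exactly for $i\in\omega_\tau\{1,\dots,n_1\}$, among the $i\leq n$. We call $\omega=(\omega_\tau)$ the \emph{interlacing} of $(\psi,s)$.

\begin{prop}\label{prop:arthur}
\leavevmode
\begin{enumerate}
\item An automorphic representation of $\mbf G$ of weight $\lambda$ with $\gap(\lambda)>0$, which has $K$-fixed vectors and lies in $\Pi_\phi$ at $v_0$, belongs to the global packet of a parameter.
\item Let $\psi$ be a parameter which at $p$ is that of an irreducible principal series. For $\pi\in\Pi_\phi$, the global packet has exactly one member which has $K$-fixed vectors and is equal to $\pi$ at $v_0$. There is a character $\eta_\psi$ of $S_\psi$ such that this member has multiplicity one if $\langle\cdot,\pi\rangle|_{S_\psi}=\eta_\psi$, and multiplicity zero otherwise. Every automorphic representation with Galois representation $r(\psi)$ lies in the global packet.
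\item For $s\neq\pm1$ in $S_\psi$ we have $\eta_\psi(s)=e(s)\sgn(\omega)$, where the sign $e(s)$ does not depend on $\psi$.
\end{enumerate}
\end{prop}

\begin{proof}
These are statements of the endoscopic classification \cite{ar,mok}, in the form proved for generic parameters of inner forms in \cite[Theorem 1.7.1]{kmsw}, \cite{cz} and \cite{is}. For the results on which the classification rests, see \cite{agikms,hd}. In (1), a non-generic parameter would force $\gap(\lambda)=0$. In (2), the local characters at the finite places other than $v_0$ are trivial, so $\eta_\psi$ is the product of the archimedean characters.

At a real place the centralizer is $\{\pm1\}^n$, with factors ordered by the weights. The character attached to a compact form takes alternating values on consecutive factors; see the appendices of \cite{bech} and \cite{cr}. Up to a constant, its value at $s$ is thus $(-1)^{\omega_\tau(1)+\dots+\omega_\tau(n_1)}$. Up to a constant again, this is $\sgn(\omega_\tau)$.
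\end{proof}

We call $\pi$ \emph{automorphic for $\psi$} if the condition in (2) holds. By the product formula, $\eta_\psi(-1)$ is the value at $-1$ prescribed for $\Pi_\phi$. So every extension of $\eta_\psi$ to $S$ comes from $\Pi_\phi$, and for $s\in S$ we get
\begin{equation}\label{eqn:count}
\sum_{\pi\text{ automorphic}}\langle s,\pi\rangle=
\begin{cases}[S:S_\psi]\,\eta_\psi(s)&\text{if }s\in S_\psi,\\0&\text{otherwise.}\end{cases}
\end{equation}

\subsection{Forms of finite slope}

The center of $\mbf G(F_{v_0})$ is compact and $\pi\in\Pi_\phi$ is supercuspidal. So for a small open subgroup $K_{v_0}$, the Hecke algebra of level $K_{v_0}$ contains an idempotent $e_\pi$ which has rank one on $\pi$ and kills every other irreducible representation. We set
\[
V_\pi=e_\pi\,\mc C^0\big(\mbf G(F)\backslash\mbf G(\mbf A_F^\infty)/K_{v_0}K,\,L\big)^{\mathrm{an}}.
\]

Let $\mc H$ be the polynomial ring over $\mc O_L$ on the coefficients of one monic polynomial of degree $N$ for each place of $E$ prime to $p\mf nv_0$ (and split over $F$, in Case U). It acts on $V_\pi$ through the Hecke polynomials which compute characteristic polynomials of Frobenius. To a character $\delta$ of $T$ we attach
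\[
\theta=\delta\,\delta_B^{-1}\cdot(1,\varepsilon^{-1},\dots,\varepsilon^{1-n}).
\]
In Case O we sometimes extend $\theta$ to an $N$-tuple by $\theta_{N+1-i}=\varepsilon^{1-N}\theta_i^{-1}$.

\begin{defi}
A point is a pair $z=(f,\theta)$, where $f:\mc H\to\Qpb$ is a homomorphism and $\theta:T\to\Qpb^\times$ is a locally analytic character. Its weight is $\theta|_{T_0}$. We let $m_\pi(z)$ be the dimension of the generalized eigenspace for $(f,\delta)$ in the subspace of $J_B(V_\pi)\otimes_L\Qpb$ on which $T_0$ acts through $\delta$. We put $m(z)=\sum_\pi m_\pi(z)$, and say that $z$ occurs if $m(z)\neq0$.
\end{defi}

Here $J_B$ is the Emerton--Jacquet functor. For $a$ in the monoid algebra $\mc H[T^+]$, we write $a(z)$ for its image under $(f,\theta)$. Once an element $t\in T^{++}$ is chosen, the \emph{slope} of $z$ is $\val\theta(t)$.

If $\theta$ is locally algebraic we write $\delta=\lambda\chi\delta_B^{1/2}$, with $\lambda$ algebraic and $\chi$ smooth. Then
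\begin{equation}\label{eqn:theta}
\theta_i=x^{\lambda_i+1-i}\,\chi_i\,|\cdot|^{(1-N)/2}.
\end{equation}
We put $\gap(\theta)=\gap(\lambda)$.

\begin{prop}\label{prop:eigen}
Let $t\in T^{++}$, $a\in\mc H[T^+]$ and $h\geq 0$.
\begin{enumerate}
\item If $z$ occurs then $|a(z)|\leq1$. In a given weight, only finitely many points of slope at most $h$ occur.
\item The sum $\sum_z m_\pi(z)a(z)\theta(t)$, taken over the points of weight $\kappa$, is a rigid analytic function of $\kappa$.
\item The points with $m_\pi(z)\neq0$ form a rigid space which is finite over the character variety of $T$. It is locally finite over weight space, and its components have the dimension of weight space. In particular a limit of such points is again one. If $z$ is one of them and $\kappa_j$ tends to its weight, then $z$ is a limit of such points of weight $\kappa_j$.
\item Suppose that $\theta$ is locally algebraic, of slope at most $h$, and that $\gap(\theta)$ is large enough in terms of $h$ and $t$. Then the generalized eigenspace of $z$ consists of locally algebraic vectors.
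\end{enumerate}
\end{prop}

\begin{proof}
This is the standard theory of eigenvarieties for groups which are compact at infinity. See \cite[Proposition 4.2.36, Lemma 4.4.2 and Theorem 4.4.5]{em}, and \cite[Section 3]{lo}, which allows an arbitrary idempotent. The sum in (2) is the trace of a compact operator on a family of Banach spaces over weight space.
\end{proof}

\subsection{Category $\mc O$}\label{subsec:O}

Say that a parameter $\psi$ is \emph{good} if it is unramified at $p$ and, for each $v\mid p$, the $N$ eigenvalues of the linearized crystalline Frobenius of $r=r(\psi)$ are distinct. By temperedness, no two of them have ratio $q_v$. The representation of $G$ attached to $\psi$ is then an irreducible principal series, and its Jacquet module is multiplicity free.

A \emph{refinement} $R$ is an ordering $(\varphi_1,\dots,\varphi_N)$ of these eigenvalues at each $v\mid p$. In Case O we require $\varphi_i\varphi_{N+1-i}=q_v^{N-1}$. For $w\in W$ define a character of $T$ by
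\[
(\theta_{R,w})_i=x^{(ww_0k)_i}\unr(\varphi_i).
\]
Let $z_{R,w}$ be the point formed by $\theta_{R,w}$ and the Hecke eigenvalues of $\psi$. The corresponding $\delta$ is $(ww_0\cdot\lambda)\delta_R$, with $\delta_R$ smooth and independent of $w$. The refinement defines a triangulation of the $(\varphi,\Gamma)$-module of $r$ at each $v$. We define $w_R\in W$ by requiring its parameter to be $\theta_{R,w_R}$.

Let $N_0$ be a compact open subgroup of the unipotent radical of $B$. For $M$ in category $\mc O$ with algebraic weights, $\mc H[T^+]$ acts on $\Hom_{\mathrm U(\mf g)}(M,V_\pi)^{N_0}$. Let $\mc N_\pi(M)$ be the generalized eigenspace for $\delta_R$ and the Hecke eigenvalues of $\psi$. We define
\[
c_\pi(R,w)=\dim\mc N_\pi(L(ww_0\cdot\lambda)).
\]
Using the functor of Orlik and Strauch, and the opposite dual of \cite{bc}, we also set
\[
C(R,w)=\mc F_{B^-}^G\big(L(ww_0\cdot\lambda)^-,\delta_R\delta_B^{-1}\big).
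\]
This representation is irreducible \cite{os}.

\begin{prop}\label{prop:O}
Let $\psi$ be good.
\begin{enumerate}
\item The functor $\mc N_\pi$ is exact, and $\dim\mc N_\pi(M(ww_0\cdot\lambda))=m_\pi(z_{R,w})$.
\item We have $c_\pi(R,w)\neq0$ if and only if $C(R,w)$ embeds in $V_\pi[r]$.
\item We have $c_\pi(R,w_0)=d(\psi)$ if $\pi$ is automorphic for $\psi$, and $c_\pi(R,w_0)=0$ otherwise.
\item For every $w$,
\begin{equation}\label{eqn:KL}
c_\pi(R,w)=\sum_{y\leq w}(-1)^{\ell(w)-\ell(y)}P_{y,w}(1)\,m_\pi(z_{R,y}).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Parts (1) and (2) are in \cite[Section 5.2]{bhs}; see also \cite[Section 3]{hhs}. Exactness holds for the locally analytic vectors of an admissible Banach representation whose restriction to a compact open subgroup $K'$ is a finite sum of copies of $\mc C^0(K',L)$. Completed cohomology has this property, and exactness passes to the summand cut out by $e_\pi$. Breuil's adjunction formula \cite[Th\'eor\`eme 4.3]{br} identifies $\Hom_G(C(R,w),V_\pi[r])$ with the eigenspace inside the finite-dimensional space $\mc N_\pi(L(ww_0\cdot\lambda))$. This gives (2).

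The space $\Hom_{\mathrm U(\mf g)}(L(\lambda),V_\pi)$ consists of classical automorphic forms, so (3) follows from Proposition \ref{prop:arthur}. Part (4) follows from (1) and the Kazhdan--Lusztig character formula \cite[Section 8.4]{hum}.
\end{proof}

Recall that $P_{y,w}(1)\geq1$ if $y\leq w$, and that $P_{y,w}=0$ otherwise.

\section{Points of small slope and crystalline points}

\subsection{Small slope}

Call a set of characters of $T$ \emph{bounded} if, for each $y\in T$, the number $\val\theta(y)$ is bounded as $\theta$ runs over the set.

\begin{lemm}\label{lemm:bounded}
The characters of the occurring points of slope at most $h$ form a bounded set.
\end{lemm}

\begin{proof}
Given $y$, choose $j$ with $t^jy^{\pm1}\in T^+$. Proposition \ref{prop:eigen}(1) gives $\pm\val\theta(y)\geq-jh$.
\end{proof}

\begin{lemm}\label{lemm:small}
Let $\theta$ be a locally algebraic character in a given bounded set. If $\gap(\theta)$ is large enough, the following hold.
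\begin{enumerate}
\item The normalized principal series $\Ind\chi$ is irreducible and $\chi$ is regular. At each $v\mid p$, its $L$-parameter is a sum of $N$ distinct characters.
\item We have $m_\pi(f,\theta)=d(\psi)$ if $f$ is the system of eigenvalues of a parameter $\psi$ of weight $\lambda$, which at $p$ is that of $\Ind\chi$, and for which $\pi$ is automorphic. In all other cases $m_\pi(f,\theta)=0$.
\item Let $\psi$ be a parameter of weight $\lambda$ which at $p$ is that of $\Ind\chi$. At each $v\mid p$, the triangulation of $r(\psi)$ given by the ordering $\chi$ has parameter $\theta$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\varpi$ be a uniformizer of $F_v$ and $\alpha$ a positive root. By \eqref{eqn:theta} and boundedness, $\val\chi(\alpha^\vee(\varpi))$ tends to $-\infty$ with the gap. So $\chi$ is regular, the characters $\chi_i$ (and $\chi_i^{-1}$, in Case O) are distinct, and no $\chi\circ\alpha^\vee$ is equal to $|\cdot|^{\pm1}$. This proves (1).

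By Proposition \ref{prop:eigen}(4), $m_\pi(f,\theta)$ counts classical forms of weight $\lambda$. By (1), the only irreducible smooth representation whose Jacquet module contains $\chi\delta_B^{1/2}$ is $\Ind\chi$, and it contains it once. Thus (2) follows from Proposition \ref{prop:arthur}.

In (3), the representation $r(\psi)$ is crystabelline at $v$. The triangulation has parameter $\theta'=\theta x^{uk-k}$ for some $u\in\prod_{\tau\mid v}\mf S_N$. Since the $(\varphi,\Gamma)$-module is \'etale, $\val(\theta'_1\cdots\theta'_i)(\varpi)\geq0$ for all $i$. The partial sums of $u_\tau k_\tau-k_\tau$ are at most $0$, and one of them is at most $-\gap(\theta)$ if $u_\tau\neq1$. Boundedness therefore forces $u=1$.
\end{proof}

By Proposition \ref{prop:eigen}(3), the points of Lemma \ref{lemm:small} are Zariski dense in the eigenvariety. They also accumulate at each of its points of locally algebraic weight. Interpolation of pseudocharacters \cite[Section 7.5]{bech} then attaches to every occurring point $(f,\theta)$ a semisimple representation $r$ of $\Gal_E$. From now on we write $(r,\theta)$ for this point.

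The Sen weights of $r$ are the weights of $\theta_1,\dots,\theta_N$. The trace on the Weil group at $v_0$ is constant on the eigenvariety, so
\begin{equation}\label{eqn:v0}
(r|_{W_{E_{v_0}}})^{\mathrm{ss}}\simeq\phi\otimes|\cdot|^{(1-N)/2}.
\end{equation}

\subsection{A necessary condition}

For residually irreducible $r$ the next result is known; see \cite{br,bhs}. We give a proof, since at a reducible point a family of representations may specialize to an extension which is not de Rham.

\begin{prop}\label{prop:necessary}
Let $\psi$ be good and $r=r(\psi)$. If $(r,\theta)$ occurs, then $\theta=\theta_{R,w}$ for a refinement $R$ and an element $w\geq w_R$.
\end{prop}

\begin{proof}
Fix $v\mid p$. The Sen weights of $r$ are integers, so $\theta$ is locally algebraic. Let $Y$ be an irreducible component of a small affinoid neighborhood of the point in the reduced eigenvariety. The points of Lemma \ref{lemm:small} are Zariski dense in $Y$.

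After a finite cover and a blow-up, the pseudocharacter on $Y$ comes from a representation on a vector bundle \cite[Lemma 7.8.11]{bech}. We apply Lemma \ref{lemm:small}(3) and \cite[Corollary 6.3.10]{kpx}. After a further proper birational modification, the family of $(\varphi,\Gamma)$-modules at $v$ has a filtration by coherent submodules. On a dense Zariski open set this filtration is a triangulation, whose parameter is the universal character.

Pull back to a smooth connected affinoid curve $C$ which meets this open set and has a point $y$ above $(r,\theta)$. Let $D$ be the resulting $(\varphi,\Gamma)$-module over $C$. Let $D_i\subset D$ be the saturation of the image of the $i$-th step, so that $D/D_i$ is torsion free. The product of $C$ with an annulus is regular of dimension two, so $D_i$ is locally free. It is a $(\varphi,\Gamma)$-module of rank $i$, and $D_{i,y}\to D_y$ is injective.

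The Sen polynomial of $D_i$ and the character of its determinant \cite[Theorem 6.2.14]{kpx} vary analytically on $C$. Hence $D_{i,y}$ has the Sen weights of $\theta_1,\dots,\theta_i$, and its determinant has character $\theta_1\cdots\theta_i$.

The Galois representation at $y$ has semisimplification $r$. A Jordan--H\"older filtration of it induces filtrations on all the $D_{i,y}$. The associated graded modules form a chain
\[
D'_1\subset\dots\subset D'_N=D_{\mathrm{rig}}(r|_{\Gal_{F_v}}),
\]
with the same ranks, Sen weights and determinants. The saturations $D''_i$ of the $D'_i$ form a triangulation of a crystalline module. It comes from an ordering $R$ of the Frobenius eigenvalues.

The characters of $\det D'_i$ and $\det D''_i$ differ by an algebraic character. Thus $\theta=\theta_{R,w}$ at $v$, for some $w\in\prod_{\tau\mid v}\mf S_N$. In Case O, the relation $\theta_i\theta_{N+1-i}=\varepsilon^{1-N}$ shows that $R$ is a refinement and that $w$ lies in the Weyl group.

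Finally, $D'_i\subset D''_i$ is an inclusion of crystalline modules of the same rank. Comparing their Hodge filtrations, we see that for each $\tau$ and $j$ the $j$-th largest Sen weight of $D'_i$ is at least that of $D''_i$. By the tableau criterion for the Bruhat order, these inequalities say that $ww_0\leq w_Rw_0$. Hence $w\geq w_R$.
\end{proof}

\begin{coro}\label{coro:noncritical}
If $\psi$ is good and $R$ is non-critical, then $m(z_{R,w})=0$ for $w\neq w_0$, and $m(z_{R,w_0})=[S:S_\psi]\,d(\psi)$.
\end{coro}

\begin{proof}
The first claim is Proposition \ref{prop:necessary}. By \eqref{eqn:KL} it implies $m_\pi(z_{R,w_0})=c_\pi(R,w_0)$. Now apply Proposition \ref{prop:O}(3), and \eqref{eqn:count} with $s=1$.
\end{proof}

\section{The multiplicity formula}\label{sec:formula}

Fix $s\neq\pm1$ in $S$. In Case O let $\mu=1$. In Case U let $\mu$ be a unitary Hecke character of $E$, unramified outside $v_0$, which extends the quadratic character of $E/F$ and is $z/|z|$ at infinity. Let $\xi_j$ be the Galois character attached to $\mu^{N-N_j}|\cdot|^{(N_j-N)/2}$. It is crystalline at $p$.

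Write the two eigenspaces of $s$ in $\phi$ as $\phi_j\otimes\mu^{N-N_j}$, for $j=1,2$. Then $\phi_j$ is a discrete parameter for $\mbf G_{n_j}$, trivial on $\mathrm{SL}_2$. Its centralizer $S_j$ satisfies $S=S_1\times S_2$. Everything above applies to $(\mbf G_{n_j},\phi_j)$, with the same level $\mf n$.

The parameters $\psi$ for $\mbf G$ with $s\in S_\psi$ are exactly the sums
\begin{equation}\label{eqn:sum}
\psi=\psi_1\mu^{N-N_1}\boxplus\psi_2\mu^{N-N_2}
\end{equation}
which are regular at infinity, where $\psi_j$ is a parameter for $\mbf G_{n_j}$. The pair $(\psi_1,\psi_2)$ is determined by $\psi$, and $S_\psi=S_{\psi_1}\times S_{\psi_2}$.

At $v\mid\mf n$, the component of $\psi$ is parabolically induced from those of the two summands. Hence
\begin{equation}\label{eqn:index}
[S:S_\psi]\,d(\psi)=i(s)\prod_{j=1,2}[S_j:S_{\psi_j}]\,d(\psi_j),
\end{equation}
where $i(s)$ is the index of the parabolic subgroup of type $(n_1,n_2)$ in $\GL_n(\mc O_F/\mf n)$. We put $b(s)=e(s)i(s)$.

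\begin{defi}
Let $z_j=(r'_j,\theta^{(j)})$ be points for $\mbf G_{n_j}$, and let $\sigma=(\sigma_v)_{v\mid p}$ be a family of shuffles. We put
\[
\sigma(z_1,z_2)=\big(r'_1\xi_1\oplus r'_2\xi_2,\ \sigma(\theta^{(1)}\xi_1,\theta^{(2)}\xi_2)\big).
\]
A source of a point $z$ is a triple $(\sigma,z_1,z_2)$ such that $z_1$ and $z_2$ occur and $\sigma(z_1,z_2)=z$.
\end{defi}

If $t$ lies in $T^+$ or $T^{++}$, then so do the two components $t_1,t_2$ of $\sigma^{-1}t$ for their respective groups. Since $\xi_j$ takes unit values, the slope of $\sigma(z_1,z_2)$ for $t$ is the sum of the slopes of the $z_j$ for $t_j$. Both of these are non-negative. So in a given weight there are only finitely many sources of points of slope at most $h$.

\begin{theo}\label{theo:formula}
For every point $z$,
\begin{equation}\label{eqn:formula}
\sum_{\pi\in\Pi_\phi}\langle s,\pi\rangle\,m_\pi(z)=b(s)\sum_{(\sigma,z_1,z_2)}\sgn(\sigma)\,m(z_1)\,m(z_2),
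\end{equation}
where the sum on the right is over the sources of $z$.
\end{theo}

We first treat the points of small slope. Fix $t\in T^{++}$.

\begin{prop}\label{prop:classical}
For every $h$ there is a $g$ such that \eqref{eqn:formula} holds at all locally algebraic points of slope at most $h$ and gap at least $g$.
\end{prop}

\begin{proof}
We may assume that $z=(r,\theta)$ occurs or has a source. By Lemma \ref{lemm:bounded}, applied to the three groups, $\theta$ lies in a bounded set which depends only on $h$. So do the two characters $\theta^{(j)}$ obtained from $\sigma^{-1}\theta$, for any $\sigma$, and their gaps are at least $\gap(\theta)$. We choose $g$ so that Lemma \ref{lemm:small} applies to all these characters.

We claim that $r=r(\psi)$ for a parameter $\psi$ of weight $\lambda$ which at $p$ is that of $\Ind\chi$. If $z$ occurs, this is Lemma \ref{lemm:small}(2). If $z$ has a source, the same lemma gives parameters $\psi_1$ and $\psi_2$. Their sum \eqref{eqn:sum} has the required components at $p$ and at infinity, by \eqref{eqn:theta}. In this second case $s\in S_\psi$.

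The parameter $\psi$ is determined by $r$. If $s\notin S_\psi$, then $z$ has no source. The left-hand side of \eqref{eqn:formula} also vanishes, by \eqref{eqn:count}.

Suppose now that $s\in S_\psi$. Write $\psi$ as in \eqref{eqn:sum}, and $r=r_1\oplus r_2$. By Lemma \ref{lemm:small}(2), \eqref{eqn:count} and Proposition \ref{prop:arthur}(3), the left-hand side of \eqref{eqn:formula} is
\begin{equation}\label{eqn:left}
e(s)\sgn(\omega)\,[S:S_\psi]\,d(\psi).
\end{equation}

At $v\mid p$, each of the distinct characters $\chi_1,\dots,\chi_n$ belongs to exactly one of the two summands of $\psi$. This defines a shuffle $\sigma_v$. Any source of $z$ must have this shuffle, and must come from $(\psi_1,\psi_2)$. So there is only one candidate $(\sigma,z_1,z_2)$.

The triangulation of $r$ given by $\chi$ is obtained by interleaving triangulations of $r_1$ and $r_2$ according to $\sigma_v$. By Lemma \ref{lemm:small}(3) its parameter is $\theta$, whose $i$-th weight at $\tau$ is $k_{\tau,i}$. Therefore
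\[
\omega_\tau=\sigma_v\qquad\text{for all }\tau\mid v.
\]
It follows that the algebraic weight attached to $\theta^{(j)}$ is the weight of $\psi_j$. Lemma \ref{lemm:small}(2) and \eqref{eqn:count} now give $m(z_j)=[S_j:S_{\psi_j}]\,d(\psi_j)$. Since $\sgn(\sigma)=\sgn(\omega)$, formula \eqref{eqn:index} shows that the right-hand side of \eqref{eqn:formula} is equal to \eqref{eqn:left}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:formula}]
Let $\Delta(z)\in\mbf Z$ be the difference of the two sides of \eqref{eqn:formula}. For $a\in\mc H[T^+]$ and a weight $\kappa$, put
\[
\Phi_a(\kappa)=\sum_{z\text{ of weight }\kappa}\Delta(z)\,a(z)\,\theta(t).
\]
This function is analytic in $\kappa$. For the terms coming from the left-hand side, this is Proposition \ref{prop:eigen}(2). For the others, fix $\sigma$. The value of $at$ at $\sigma(z_1,z_2)$ is a finite sum of products $(a_1t_1)(z_1)\cdot(a_2t_2)(z_2)$, so the same proposition applies to each factor.

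Let $\kappa$ be locally algebraic, and put $\kappa_j=\kappa\cdot x^{j!\,(n,n-1,\dots,1)}$. Then $\kappa_j$ tends to $\kappa$, and its gap tends to infinity. Given $h$, Proposition \ref{prop:classical} shows that for large $j$ only points of slope greater than $h$ contribute to $\Phi_a(\kappa_j)$. As $\Delta(z)a(z)$ is integral, $\val\Phi_a(\kappa_j)\geq h$. Hence $\Phi_a(\kappa)=0$. The locally algebraic weights are Zariski dense, so $\Phi_a=0$. By linearity the same holds for all $a\in\mc H[T^+]\otimes\Qpb$.

Suppose that $\Delta$ is not identically zero in some weight $\kappa$. Choose $z_0=(r_0,\theta_0)$ of minimal slope in its support in this weight. That support has finitely many points of this slope, and $\mc H[T^+]$ separates points. So we may choose $a$ which is $1$ at $z_0$ and vanishes at the others. Then
\[
0=\theta_0(t)^{-j}\,\Phi_{at^{j-1}}(\kappa)=\Delta(z_0)+\sum_{z}\Delta(z)\,a(z)\left(\frac{\theta(t)}{\theta_0(t)}\right)^{j},
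\]
where the last sum is over the points of larger slope. Their slopes exceed that of $z_0$ by at least a fixed positive amount, and $a$ is bounded on them. Letting $j$ tend to infinity gives $\Delta(z_0)=0$, a contradiction.
\end{proof}

\section{The socle at endoscopic points}\label{sec:socle}

\subsection{Kazhdan--Lusztig polynomials}

Let $\psi$ be a good parameter, $r=r(\psi)$, and let $s\neq\pm1$ be in $S_\psi$. The parameters $\psi_1,\psi_2$ of \eqref{eqn:sum} are good, and $r_j=r(\psi_j)\xi_j$.

A refinement $R$ of $r$ amounts to refinements $R_1,R_2$ of the summands together with a family of shuffles $\sigma_R$. The triangulation attached to $R$ interleaves those attached to $R_1$ and $R_2$, so
\begin{equation}\label{eqn:interleave}
z_{R,w_R}=\sigma_R(z_{R_1,w_{R_1}},z_{R_2,w_{R_2}}).
\end{equation}

\begin{lemm}\label{lemm:source}
For each $y\in W$, the point $z_{R,y}$ has at most one source. It is of the form $(\sigma_R,z_{R_1,y_1},z_{R_2,y_2})$.
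\end{lemm}

\begin{proof}
Let $(\sigma,z_1,z_2)$ be a source, with Galois representations $r'_1$ and $r'_2$. Then $r'_1\xi_1\oplus r'_2\xi_2=r$. By \eqref{eqn:v0}, the representations $r'_j\xi_j$ and $r_j$ have the same semisimplified restriction at $v_0$. As $\phi$ is multiplicity free, a summand of $r$ is determined by this restriction. So $r'_j=r(\psi_j)$.

Proposition \ref{prop:necessary} now gives $z_j=z_{R'_j,y_j}$ for some $R'_j$ and $y_j$. The Frobenius eigenvalues are distinct, so comparing smooth parts gives $\sigma=\sigma_R$ and $R'_j=R_j$. Comparing weights determines $y_1$ and $y_2$.
\end{proof}

\begin{theo}\label{theo:KL}
Assume that $R_1$ and $R_2$ are non-critical. Then for all $w\in W$,
\[
\sum_{\pi\in\Pi_\phi}\langle s,\pi\rangle\,c_\pi(R,w)=(-1)^{\ell(w_0)-\ell(w)}\,\eta_\psi(s)\,[S:S_\psi]\,d(\psi)\,P_{w_R,w}(1).
\]
If $w\geq w_R$, then $C(R,w)$ embeds in $V_\pi[r]$ for some $\pi$ with
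\begin{equation}\label{eqn:sign}
\langle s,\pi\rangle=(-1)^{\ell(w_0)-\ell(w)}\eta_\psi(s).
\end{equation}
If $w\not\geq w_R$, it embeds in $V_\pi[r]$ for no $\pi$.
\end{theo}

\begin{proof}
By Lemma \ref{lemm:source}, Corollary \ref{coro:noncritical} and \eqref{eqn:interleave}, the point $z_{R,y}$ has no source unless $y=w_R$. So Theorem \ref{theo:formula} shows that $\sum_\pi\langle s,\pi\rangle m_\pi(z_{R,y})$ vanishes for $y\neq w_R$. Let $A$ be its value at $y=w_R$. By \eqref{eqn:KL},
\[
\sum_\pi\langle s,\pi\rangle\,c_\pi(R,w)=(-1)^{\ell(w)-\ell(w_R)}P_{w_R,w}(1)\,A.
\]
Take $w=w_0$, for which $P_{w_R,w_0}=1$. Proposition \ref{prop:O}(3) and \eqref{eqn:count} give
\[
(-1)^{\ell(w_0)-\ell(w_R)}A=\eta_\psi(s)\,[S:S_\psi]\,d(\psi).
\]
This proves the formula.

If $w\geq w_R$ then $P_{w_R,w}(1)>0$. The numbers $c_\pi(R,w)$ are non-negative, so one of them is positive with $\pi$ satisfying \eqref{eqn:sign}. We conclude by Proposition \ref{prop:O}(2). If $w\not\geq w_R$, then $c_\pi(R,w)\leq m_\pi(z_{R,w})=0$ by Proposition \ref{prop:necessary}.
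\end{proof}

\begin{rema}\label{rema:check}
The constant $A$ can also be computed from the right-hand side of \eqref{eqn:formula}, which gives a check on the signs. Comparing weights in \eqref{eqn:interleave} gives $w_Rw_0=\sigma_R\omega^{-1}$. Therefore
\[
e(s)\sgn(\sigma_R)=(-1)^{\ell(w_0)-\ell(w_R)}\eta_\psi(s),
\]
in agreement with the proof.
\end{rema}

\begin{coro}\label{coro:each}
Assume in addition that $r_1$ and $r_2$ are irreducible, as is automatic when $\phi$ has two summands. Let $\pi^+$ be any member which is automorphic for $\psi$, and $\pi^-$ any member which is not. Then
\[
c_{\pi^+}(R,w)-c_{\pi^-}(R,w)=(-1)^{\ell(w_0)-\ell(w)}\,d(\psi)\,P_{w_R,w}(1).
\]
\end{coro}

\begin{proof}
Here $S_\psi=\{\pm1,\pm s\}$. Let $s'\in S\smallsetminus S_\psi$. By \eqref{eqn:v0}, a point with Galois representation $r$ has no source relative to $s'$. So $\sum_\pi\langle s',\pi\rangle c_\pi(R,w)=0$, by Theorem \ref{theo:formula} and \eqref{eqn:KL}. By Fourier inversion on $S$, the number $c_\pi(R,w)$ depends only on $\langle s,\pi\rangle$. Each of the two values is taken by $[S:S_\psi]$ members.
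\end{proof}

\begin{exam}
Suppose that $p$ splits completely in $F$. A two-dimensional crystalline representation of $\Gal_{\mbf Q_p}$ has a critical refinement only if it is reducible. So Theorem \ref{theo:KL} covers every refinement of a good parameter with two summands, provided that each has dimension at most two and is irreducible at the places above $p$. This applies to $\mathrm U(3)$, to $\mathrm U(4)$, and to the parameters of Yoshida type for $\mathrm{SO}(5)$.
\end{exam}

\begin{exam}\label{exam:singular}
In Case U take $F=\mbf Q$ and $n_1=n_2=2$. Suppose that $r_1$ has the two largest weights, and let $R$ list the eigenvalues of $r_2$ first. Then $w_R=2143$. For $w=4231$ we have $P_{w_R,w}=1+q$, so under the hypotheses of Corollary \ref{coro:each}
\[
c_{\pi^-}(R,w)=c_{\pi^+}(R,w)+2d(\psi).
\]
Parameters with any prescribed interlacing are constructed in Theorem \ref{theo:missing}.
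\end{exam}

\subsection{Several summands}

When $\psi$ has three or more cuspidal summands, there may be no $s$ for which both $R_1$ and $R_2$ are non-critical. Theorem \ref{theo:formula} can still be iterated modulo $2$.

\begin{theo}\label{theo:parity}
Assume that $\mf n=1$. Let $\psi$ be a good parameter with $S_\psi=S$, and let $R$ be a refinement which is non-critical on each cuspidal summand of $\psi$. Then for all $w$,
\[
\sum_{\pi\in\Pi_\phi}c_\pi(R,w)\equiv P_{w_R,w}(1)\pmod 2.
\]
In particular $C(R,w)$ embeds in $\bigoplus_\pi V_\pi[r]$ whenever $P_{w_R,w}(1)$ is odd.
\end{theo}

\begin{proof}
By \eqref{eqn:KL}, it is enough to show that $m(z_{R,y})$ is odd exactly when $y=w_R$. We use induction on the number of summands. For one summand this is Corollary \ref{coro:noncritical}.

Otherwise choose $s\neq\pm1$. We have $b(s)=\pm1$. By Theorem \ref{theo:formula} and Lemma \ref{lemm:source}, $m(z_{R,y})$ is odd if and only if $z_{R,y}=\sigma_R(z_{R_1,y_1},z_{R_2,y_2})$ with both $m(z_{R_j,y_j})$ odd. By induction this means that $y_j=w_{R_j}$ for $j=1,2$. By \eqref{eqn:interleave} it means that $y=w_R$.
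\end{proof}

For a sum of Hecke characters the hypothesis on $R$ is empty. For $\mathrm U(3)$ all the non-zero Kazhdan--Lusztig polynomials are equal to $1$. In that case the theorem gives every predicted constituent, including those with $w_R=1$.

\subsection{Individual members of the packet}

\begin{theo}\label{theo:nonclassical}
Let $\psi$ be a good parameter and $r=r(\psi)$. There is a refinement $R$ such that $m_\pi(z_{R,w_0})$ is positive and independent of $\pi\in\Pi_\phi$. If $\pi$ is not automorphic for $\psi$, then $V_\pi[r]$ has a non-zero Emerton--Jacquet module but no non-zero locally algebraic vector.
\end{theo}

\begin{proof}
In Case O, each irreducible constituent of $r$ is stable under the duality of $r$, because it is determined by its restriction at $v_0$. Its weights and its Frobenius eigenvalues therefore come in pairs.

Fix $\tau\mid v\mid p$. For $i\in\mbf Z/n$, represented in $\{1,\dots,n\}$, let $a(i)$ be the irreducible constituent of $r$ which has $k_{\tau,i}$ as a weight. Choose $R$ so that, at $v$, the eigenvalue $\varphi_i$ belongs to $a(i+1)$ for $1\leq i\leq n$.

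Suppose that $z_{R,w_0}$ has a source $(\sigma,z_1,z_2)$ relative to some $s\neq\pm1$ in $S$. It gives a decomposition $r=r_1\oplus r_2$. Put $I=\sigma_v\{1,\dots,n_1\}$. The proof of Proposition \ref{prop:necessary} applies to $z_1$ and $z_2$. Indeed, it uses only that the Galois representation is crystalline with distinct weights and distinct eigenvalues. So both $k_{\tau,i}$ and $\varphi_i$ belong to $r_1$ for $i\in I$, and both belong to $r_2$ for $i\notin I$. Hence
\[
I=\{i: a(i)\subset r_1\}=\{i:a(i+1)\subset r_1\}.
\]
Then $I$ is stable under translation in $\mbf Z/n$, which is impossible as $0<n_1<n$.

Theorem \ref{theo:formula} now gives $\sum_\pi\langle s,\pi\rangle m_\pi(z_{R,w_0})=0$ for all $s\neq\pm1$. By Fourier inversion, $m_\pi(z_{R,w_0})$ does not depend on $\pi$. It is at least $c_\pi(R,w_0)$, which is positive for an automorphic member. The assertion on locally algebraic vectors follows from Proposition \ref{prop:arthur}(2).
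\end{proof}

We end by showing that the sign \eqref{eqn:sign} can be necessary, whatever the interlacing.

\begin{theo}\label{theo:missing}
Let $s\neq\pm1$ in $S$, and suppose that $\mbf G_{n_1}$ and $\mbf G_{n_2}$ each have a parameter unramified at $p$. Let $\sigma=(\sigma_v)$ and $\omega=(\omega_\tau)$ be any families of shuffles. Then there are infinitely many good parameters $\psi$ with $s\in S_\psi$ and interlacing $\omega$, each having a refinement $R$ such that:
\begin{enumerate}
\item $\sigma_R=\sigma$, and $R_1$ and $R_2$ are non-critical;
\item $C(R,w_R)$ embeds in $V_\pi[r(\psi)]$ only if $\pi$ satisfies \eqref{eqn:sign} with $w=w_R$.
\end{enumerate}
\end{theo}

\begin{proof}
We use the following construction twice. Let $z_1,z_2$ be occurring points of algebraic weight, and let $\omega'=(\omega'_\tau)$ be a family of shuffles. Choose strictly decreasing $n$-tuples $\beta_\tau$ of positive integers such that, for each $v$, the entries of $\sum_{\tau\mid v}\omega_\tau'^{-1}\beta_\tau$ are distinct.

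By Proposition \ref{prop:eigen}(3), the pair $(z_1,z_2)$ is a limit of pairs $(z_1^j,z_2^j)$ of occurring points, whose weights are obtained by adding $j!\,\omega'^{-1}\beta$. Their characters form a bounded set, and their gaps tend to infinity. For large $j$, Lemma \ref{lemm:small} shows that they come from parameters unramified at $p$, with non-critical refinements.

The sum $\psi^j$ of these two parameters is regular, with interlacing $\omega'$. By \eqref{eqn:theta} and the choice of $\beta$, its Frobenius eigenvalues at each $v\mid p$ have distinct valuations. So $\psi^j$ is good.

Start from points given by the hypothesis, and take $\omega'=\sigma$. For large $j$, Lemma \ref{lemm:small} also applies to the point $z=\sigma(z_1^j,z_2^j)$ for $\mbf G$. Fix such a $j$. By Proposition \ref{prop:arthur}(3), $m_\pi(z)=0$ whenever $\langle s,\pi\rangle\neq e(s)\sgn(\sigma)$.

Now start from this new pair, and take $\omega'=\omega$. We get good parameters with interlacing $\omega$ and refinements $R$ as in (1). By \eqref{eqn:interleave}, the points $z_{R,w_R}$ tend to $z$. Proposition \ref{prop:eigen}(3) shows that, for all but finitely many of them, $m_\pi(z_{R,w_R})=0$ whenever $\langle s,\pi\rangle\neq e(s)\sgn(\sigma)$. Then also $c_\pi(R,w_R)=0$. By Remark \ref{rema:check}, this is (2).
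\end{proof}

To deduce Theorem C(2), choose $\sigma$ and $\omega$ so that $\sigma\omega^{-1}$ is a simple reflection in $W$. Then $R$ is critical, and the only elements $w\geq w_R$ are $w_R$ and $w_0$. An automorphic member does not satisfy \eqref{eqn:sign} for $w=w_R$. So among the representations $C(R,w)$, its eigenspace contains only the locally algebraic one.

\begin{thebibliography}{99}

\bibitem{ar} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloquium Publications 61, 2013.

\bibitem{agikms} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-packets of classical groups}, arXiv:2410.13504.

\bibitem{blggt} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).

\bibitem{be} J. Bella\"iche, \emph{Nonsmooth classical points on eigenvarieties}, Duke Math. J. 145 (2008).

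\bibitem{bech} J. Bella\"iche and G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).

\bibitem{bc} J. Bergdall and P. Chojecki, \emph{An adjunction formula for the Emerton--Jacquet functor}, Israel J. Math. 223 (2018).

\bibitem{br} C. Breuil, \emph{Vers le socle localement analytique pour $\GL_n$ II}, Math. Ann. 361 (2015).

\bibitem{bhs} C. Breuil, E. Hellmann and B. Schraen, \emph{A local model for the trianguline variety and applications}, Publ. Math. IH\'ES 130 (2019).

\bibitem{ca} A. Caraiani, \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).

\bibitem{cz} R. Chen and J. Zou, \emph{Arthur's multiplicity formula for even orthogonal and unitary groups}, J. Eur. Math. Soc. 27; arXiv:2103.07956.

\bibitem{ch} G. Chenevier, \emph{Une correspondance de Jacquet--Langlands $p$-adique}, Duke Math. J. 126 (2005).

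\bibitem{cr} G. Chenevier and D. Renard, \emph{Level one algebraic cusp forms of classical groups of small rank}, Mem. Amer. Math. Soc. 237 (2015).

\bibitem{em} M. Emerton, \emph{Jacquet modules of locally analytic representations of $p$-adic reductive groups I}, Ann. Sci. \'Ec. Norm. Sup\'er. 39 (2006).

\bibitem{hd} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem{hhs} E. Hellmann, V. Hernandez and B. Schraen, \emph{Patching and multiplicities of $p$-adic eigenforms}, arXiv:2406.01129.

\bibitem{hum} J. Humphreys, \emph{Representations of semisimple Lie algebras in the BGG category $\mc O$}, Graduate Studies in Mathematics 94, 2008.

\bibitem{is} H. Ishimoto, \emph{The endoscopic classification of representations of non-quasi-split odd special orthogonal groups for generic parameters}, Int. Math. Res. Not. (2024).

\bibitem{jl} C. Johansson and J. Ludwig, \emph{Endoscopy on $\mathrm{SL}_2$-eigenvarieties}, arXiv:2205.03103.

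\bibitem{kmsw} T. Kaletha, A. M\'inguez, S. W. Shin and P.-J. White, \emph{Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731.

\bibitem{kpx} K. Kedlaya, J. Pottharst and L. Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).

\bibitem{lo} D. Loeffler, \emph{Overconvergent algebraic automorphic forms}, Proc. Lond. Math. Soc. 102 (2011).

\bibitem{lu} J. Ludwig, \emph{On endoscopic $p$-adic automorphic forms for $\mathrm{SL}_2$}, arXiv:1606.04708.

\bibitem{ma} D. Majumdar, \emph{Endoscopic transfer between eigenvarieties for definite unitary groups}, arXiv:1410.4649.

\bibitem{mo} C. M\oe glin, \emph{Paquets stables des s\'eries discr\`etes accessibles par endoscopie tordue; leur param\`etre de Langlands}, Contemp. Math. 614 (2014).

\bibitem{mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).

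\bibitem{os} S. Orlik and M. Strauch, \emph{On Jordan--H\"older series of some locally analytic representations}, J. Amer. Math. Soc. 28 (2015).

\bibitem{ur} E. Urban, \emph{Eigenvarieties for reductive groups}, Ann. of Math. 174 (2011).

\end{thebibliography}

\end{document}
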